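# Smooth cohomology of II₁ factors in degrees one, two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every derivation of a von Neumann algebra into a smooth operatorial Banach bimodule is inner. This removes the regularity hypothesis from a theorem of Galatan and Popa and solves the problem they left open. For II₁ factors we prove that the second smooth cohomology vanishes as well. In particular $H^2_w(M,\mathcal K(\mathcal H))=0$ for every II₁ factor $M\subset\mathcal B(\mathcal H)$. The corresponding statement in degree three is false, both for the hyperfinite II₁ factor and for $L(\mathbb F_\infty)$.

## 0. Introduction

Let $M$ be a von Neumann algebra and $\mathcal B$ a Banach $M$-bimodule, always assumed unital with contractive actions. We use the terminology of [GP]. A linear map from $M$ to a Banach space is *smooth* if its restriction to the unit ball $(M)_1$ is continuous from the $s^*$-topology to the norm topology. An element $T\in\mathcal B$ is *smooth* if the maps $x\mapsto xT$ and $x\mapsto Tx$ are smooth. Such elements form a closed sub-bimodule $s^*(\mathcal B)$, and $\mathcal B$ is *smooth* if $s^*(\mathcal B)=\mathcal B$. The bimodule is *operatorial* if
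$$\|pTp+(1-p)T(1-p)\|=\max\{\|pTp\|,\|(1-p)T(1-p)\|\}$$
for all $T\in\mathcal B$ and all projections $p\in M$. For smooth $\mathcal B$, the $n$-linear maps $M^n\to\mathcal B$ that are smooth in each variable separately form a complex under the Hochschild coboundary $\partial$. Its cocycles and cohomology are denoted $Z^n_s(M,\mathcal B)$ and $H^n_s(M,\mathcal B)$ [GP, 5.2].

Building on work on compact valued derivations [JP], [P1], Galatan and Popa proved that $H^1_s(M,\mathcal B)=0$ for smooth operatorial $\mathcal B$ in two cases. In the first, every II₁ factor summand of $M$ has a diffuse abelian wq-regular subalgebra. In the second, $\mathcal B$ is a sub-bimodule of some $\mathcal B(\mathcal H)$. They asked whether these restrictions are needed, and the question is still recorded as unresolved in [HPP]. We show that they are not needed.

**0.1. Theorem.** *Let $M$ be any von Neumann algebra and $\mathcal B$ a smooth operatorial Banach $M$-bimodule. Every derivation $\delta:M\to\mathcal B$ is smooth, and $\delta=\operatorname{ad}T$ for some $T\in\mathcal B$ with $\|T\|\le\|\delta\|$.*

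Here $\operatorname{ad}T(x)=Tx-xT$. A smooth derivation into any Banach bimodule takes its values in the smooth part, because $x\delta(y)=\delta(xy)-\delta(x)y$. So 0.1 covers both alternatives of [GP, Theorem 0.1].

It is then natural to ask whether $H^n_s(M,\mathcal B)=0$ in every degree. Our main result is that this holds in degree two.

**0.2. Theorem.** *If $M$ is a II₁ factor and $\mathcal B$ is a smooth operatorial Banach $M$-bimodule, then $H^2_s(M,\mathcal B)=0$.*

Rădulescu [Ra] proved that the second weakly continuous cohomology with values in the compact operators vanishes for factors with property $(\Gamma)$ or with a Cartan subalgebra. Theorem 0.2 removes these assumptions.

**0.3. Corollary.** *For every II₁ factor $M$ acting normally on $\mathcal H$, one has $H^2_w(M,\mathcal K(\mathcal H))=0$. Thus, a weakly continuous linear map $M\to\mathcal B(\mathcal H)$ that is a derivation modulo $\mathcal K(\mathcal H)$ is the sum of a derivation and a compact valued map.*

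The general vanishing stops there.

**0.4. Theorem.** *Let $M$ be the hyperfinite II₁ factor or $L(\mathbb F_\infty)$. There is a smooth operatorial Banach $M$-bimodule $\mathcal B_0$ with $H^3_s(M,\mathcal B_0)\ne0$.*

Two recent preprints are closely related. The solution of the similarity problem in [O1] gives $H^1(M,\mathcal B(\mathcal H))=0$, and the solution of the Kadison–Ringrose problem in [O2] gives $H^n(M,M)=0$ for all $n$. These statements concern different coefficients, and our proofs use neither of them. However, the proof of 0.2 shares two ideas with [O2]. One is to average a cocycle along a random walk whose increments come from Popa's free independence theorem [P2], [P3]. The other is to test the result on sums of words in distinct free letters, estimated by Haagerup's inequality. The argument of [O2] averages in one variable and uses that the cochains take values in $M$. We average at all three vertices of a 2-simplex, as is done in bounded cohomology by means of Poisson boundaries ([BM]; see [DP] for II₁ factors). The use of Hankel type test elements goes back to [P1] and also appears in [O1].

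Section 1 proves 0.1, by observing that the operatorial axiom lets one apply the representation theorem of Magajna [Ma] and Pop [Po] in a corner of a II₁ factor. Section 2 reduces 0.2 and 0.3 to an averaging theorem. Section 3 proves a combinatorial result about cocycles on a free group algebra, and Section 4 deduces the averaging theorem from it. Section 5 proves 0.4, and Section 6 contains some comments.

## 1. Operatorial bimodules and their first cohomology

We use the following two results of [GP] (Theorems 0.1 and 0.2 there).

(a) If $N$ has no II₁ factor as a direct summand, then every smooth derivation $\delta$ of $N$ into an operatorial Banach $N$-bimodule is implemented by an element of that bimodule of norm at most $\|\delta\|$.

(b) If $M$ acts normally on $\mathcal H$ and $\mathcal B\subset s^*(\mathcal B(\mathcal H))$ is a closed sub-bimodule, then every derivation $M\to\mathcal B$ is implemented by an element of $\mathcal B$.

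We also use two elementary facts [GP, 1.2 and 1.8]. Quotients of smooth operatorial bimodules are smooth and operatorial. A smooth element of an operatorial bimodule that commutes with a diffuse von Neumann subalgebra is zero.

**1.1. Proposition.** *Every smooth operatorial Banach bimodule $\mathcal B$ over a II₁ factor $M$ is isomorphic to a closed sub-bimodule of $s^*(\mathcal B(\mathcal H))$, for some normal representation of $M$ on $\mathcal H$.*

*Proof.* Choose $2\times2$ matrix units $e_{ij}$ in $M$ with $e_{11}+e_{22}=1$. Put $N=e_{11}Me_{11}$ and $\mathcal E=e_{11}\mathcal Be_{11}$. For $T_1,T_2\in\mathcal E$, the element $D=T_1+e_{21}T_2e_{12}$ has norm $\max_i\|T_i\|$, because $\mathcal B$ is operatorial. For $a_i,b_i\in N$ we have
$$a_1T_1b_1+a_2T_2b_2=(a_1+a_2e_{12})D(b_1+e_{21}b_2).$$
Hence
$$\|a_1T_1b_1+a_2T_2b_2\|\le\|a_1a_1^*+a_2a_2^*\|^{1/2}\,\max_i\|T_i\|\,\|b_1^*b_1+b_2^*b_2\|^{1/2}.$$
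By [Ma, Theorem 2.1] or [Po], a Banach bimodule over a unital C\*-algebra $N$ satisfying this inequality admits an isometric bimodule map $\iota$ into $\mathcal B(\mathcal H_0)$, for some unital representation of $N$ on $\mathcal H_0$.

Each $\iota(T)$ is smooth. So every vector in the range of $\iota(T)$ or of $\iota(T)^*$ defines a normal functional on $N$. We may therefore replace $\mathcal H_0$ by the subspace on which the representation is normal.

The map $T\mapsto(\iota(e_{1i}Te_{j1}))_{i,j}$ is now a bimodule map over $M=M_2(N)$ into $\mathcal B(\mathcal H_0\oplus\mathcal H_0)$. It changes norms by a factor of at most 4, so its range is closed and consists of smooth operators. ∎

**1.2. Lemma.** *Every derivation $\delta$ of a von Neumann algebra $M$ into a smooth Banach bimodule $\mathcal B$ is smooth.*

*Proof.* By [R], $\delta$ is bounded. We first show that $\|\delta(e_n)\|\to0$ for mutually orthogonal projections $e_n$. Since $\delta(e_n)=\delta(e_n)e_n+e_n\delta(e_n)$, by symmetry it suffices to treat $\delta(e_n)e_n$.

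Suppose, after passing to a subsequence, that $|\varphi_n(\delta(e_n)e_n)|\ge c>0$ with $\varphi_n\in(\mathcal B^*)_1$. For $S\subset\mathbb N$ put $e_S=\sum_{k\in S}e_k$ and $\mu_n(S)=\varphi_n(e_S\delta(e_n)e_n)$. These are uniformly bounded finitely additive measures, and $\mu_n(\{n\})=0$ because $e_n\delta(e_n)e_n=0$. By Rosenthal's lemma [Ro] there is an infinite set $S$ with $|\mu_n(S)|<c/2$ for all $n\in S$. But for $n\in S$,
$$(1-e_S)\delta(e_n)e_n=\delta(e_S)e_n,$$
and this tends to 0 in norm. This is a contradiction.

It follows that for a net of projections $q_i\downarrow0$, the net $\delta(q_i)$ is Cauchy. Let $T$ be its limit. For $j\ge i$ we have $\delta(q_j)=\delta(q_i)q_j+q_i\delta(q_j)$. Hence $T=q_iT$ for all $i$, and $T=0$ by smoothness.

So the functionals $\varphi\circ\delta$, $\varphi\in(\mathcal B^*)_1$, are normal and tend to 0 uniformly on projections decreasing to 0. By Akemann's theorem [T, III.5.4], they are $s^*$-equicontinuous on $(M)_1$. ∎

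*Proof of Theorem 0.1.* By 1.2, $\delta$ is smooth. Write $M=M_0\oplus\bigoplus_{i\in I}M_i$, where the $M_i=Mz_i$ are II₁ factors and $M_0$ has no such summand. Choose diffuse abelian von Neumann subalgebras $A_i\subset M_i$ and put $N=M_0\oplus\bigoplus_iA_i$. By (a) there is $T\in\mathcal B$ with $\|T\|\le\|\delta\|$ such that $\delta'=\delta-\operatorname{ad}T$ vanishes on $N$.

Since $\delta'(z_i)=0$, the derivation $\delta'$ maps $M_i$ into $z_i\mathcal Bz_i$. By 1.1 and (b), it is implemented on $M_i$ by some $T_i\in z_i\mathcal Bz_i$. This element commutes with $A_i$, so $T_i=0$. Thus $\delta'$ vanishes on every summand, and by smoothness on $M$. ∎

## 2. Averaging 2-cocycles

In this section and in Section 4, $(M,\tau)$ is a II₁ factor acting normally on $\mathcal H$, and $\Phi\in Z^2_s(M,s^*(\mathcal B(\mathcal H)))$. By the uniform boundedness principle $\Phi$ is bounded, and we assume $\|\Phi\|\le1$. The cocycle identity reads
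$$x\Phi(y,z)-\Phi(xy,z)+\Phi(x,yz)-\Phi(x,y)z=0.$$
Put
$$\kappa(\rho)=\sup\{\|\Phi(x,y)\|: x,y\in(M)_1,\ \|x\|_2,\|y\|_2\le\rho\}.$$

We often use the following *cutting* remark. If $x\in(M)_1$ and $\|x\|_2\le\rho$, then $x1_{(\varepsilon,1]}(|x|)$ is within $\varepsilon$ of $x$ in norm, and lies in $qMq$ for a projection $q$ with $\tau(q)\le2\rho^2/\varepsilon^2$.

**2.1. Lemma.** *1° $\kappa(\rho)\to0$ as $\rho\to0$.*

*2° Let $x,y\in(M)_1$ and let $q$ be a projection with $\tau(q)\le\rho^2$. If $y=qy$, then $\|\Phi(x,y)-\Phi(x,q)y\|\le2\kappa(\rho)$. If $x=xq$, then $\|\Phi(x,y)-x\Phi(q,y)\|\le2\kappa(\rho)$.*

*Proof.* 1° Fix $\varepsilon>0$. Let $Y_k$ be the set of $y\in(M)_1$ such that $\|\Phi(x,y)\|\le\varepsilon$ whenever $x\in(M)_1$ and $\|x\|_2\le1/k$. These sets are closed and cover the complete metric space $((M)_1,\|\cdot\|_2)$. So some $Y_k$ has an interior point $y_0$.

If $\tau(q)$ is small enough and $y\in(qMq)_1$, then both $(1-q)y_0(1-q)$ and $(1-q)y_0(1-q)+y$ belong to $Y_k$. Hence $\|\Phi(x,y)\|\le2\varepsilon$ for $x\in(M)_1$ with $\|x\|_2\le1/k$. By cutting, $\kappa(\rho)\le3\varepsilon$ for small $\rho$.

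2° Apply the cocycle identity to $(x,q,y)$. ∎

Let $\nu$ be a finitely supported probability measure on $\mathcal U(M)$, and let $w_0,w_1,w_2$ be independent with law $\nu$. Define
$$\Phi_\nu(x,y)=\mathbb E\,w_0^*\Phi(w_0xw_1^*,w_1yw_2^*)w_2,$$
$$F'_\nu(x)=\mathbb E\,w_0^*\Phi(w_0,x),\qquad F''_\nu(x)=\mathbb E\,w_0^*\Phi(w_0xw_1^*,w_1).$$
Then
$$\Phi-\Phi_\nu=\partial(F'_\nu-F''_\nu).\tag{2.1}$$
To check this, put $f(u_0,u_1,u_2)=u_0^*\Phi(u_0u_1^*,u_1u_2^*)u_2$ for unitaries $u_j$. The cocycle identity becomes
$$f(u_1,u_2,u_3)-f(u_0,u_2,u_3)+f(u_0,u_1,u_3)-f(u_0,u_1,u_2)=0.\tag{2.2}$$
With $u_j'=w_ju_j$, apply (2.2) to $(u_0',u_0,u_1,u_2)$, $(u_0',u_1',u_1,u_2)$ and $(u_0',u_1',u_2',u_2)$. The expectation of the alternating sum is (2.1) evaluated at $(u_0u_1^*,u_1u_2^*)$.

The next result is proved in Section 4.

**2.2. Theorem.** *There is a net of finitely supported probability measures $\nu_i$ on $\mathcal U(M)$ such that $\Phi_{\nu_i}(x,y)-x\Phi_{\nu_i}(1,1)y\to0$ weakly for all $x,y\in M$.*

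Weak limits of smooth maps need not be smooth, so some work is needed to obtain a smooth primitive from it.

**2.3. Proposition.** *There is a smooth linear map $G:M\to s^*(\mathcal B(\mathcal H))$ with $\partial G=\Phi$.*

*Proof.* Choose partitions $\mathcal P_k$ of 1 into $m_k$ projections of trace $1/m_k$, each refining the previous one, with $m_k\to\infty$ so fast that the numbers $\kappa_k=\kappa(m_k^{-1/2})$ are summable. Let $\mathcal V_k$ be the group of all $\sum_{p\in\mathcal P_k}\pm p$, and let $\lambda_k$ be its Haar measure. Note that $\int u\otimes u\,d\lambda_k=\sum_{p\in\mathcal P_k}p\otimes p$.

*Step 1: a bounded primitive.* Pass to a subnet in 2.2 along which $\Phi_{\nu_i}(1,1)$ converges weakly, say to $\theta$. Since $\Phi_{\nu*\lambda}=(\Phi_\nu)_\lambda$, we get $\Phi_{\nu_i*\lambda_k}(x,y)\to x\theta_ky$, where $\theta_k=\sum_{p\in\mathcal P_k}p\theta p$. Moreover $\|\theta_k\|\le\kappa_k$, because
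$$\Phi_{\nu*\lambda_k}(1,1)=\mathbb E\sum_{p\in\mathcal P_k}p\,w_0^*\Phi(w_0pw_1^*,w_1pw_2^*)w_2\,p.$$
So there is a net of measures $\nu$, eventually right $\mathcal V_k$-invariant for each $k$, along which $\Phi_\nu\to0$ pointwise weakly. We may assume that $F'_\nu$ and $F''_\nu$ converge pointwise weakly to maps $F'$ and $F''$. By (2.1), $F=F'-F''$ satisfies $\partial F=\Phi$. Put
$$C_k=-\sum_{p\in\mathcal P_k}pF'(p).$$

*Step 2.* We claim that
$$\limsup_{x\in(M)_1,\ \|x\|_2\to0}\|F(x)-(C_kx-xC_k)\|\le2\kappa_k.\tag{2.3}$$
Fix $k$ and a right $\mathcal V_k$-invariant measure $\nu$, and let $w$ have law $\nu$. Sums below run over $p\in\mathcal P_k$. By invariance, $F'_\nu(x)=\mathbb E\sum pw^*\Phi(wp,x)$. Put
$$C=-\sum pF'_\nu(p)=-\mathbb E\sum pw^*\Phi(wp,p).$$
The cocycle identity for $(wp,p,x)$ gives
$$F'_\nu(x)=\sum p\Phi(p,x)+\mathbb E\sum pw^*\Phi(wp,px)+Cx.\tag{2.4}$$

By cutting, we may assume that $x\in(qMq)_1$ with $\tau(q)\le\rho^2$ and $\rho\to0$. We may also assume that $q$ commutes with $\mathcal P_k$: replace $q$ by the sum of the left supports of the elements $pq$, which multiplies its trace by at most $m_k$. Write $q_p=pq$. Below, $o(1)$ denotes an operator whose norm tends to 0 with $\rho$, uniformly in $\nu$ and $x$.

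The first sum in (2.4) is $o(1)$. By 2.1.2°, the second equals
$$\Big(\mathbb E\sum pw^*\Phi(wp,q_p)q_p\Big)x+o(1).$$
The operator in parentheses is block diagonal, with blocks of norm at most $\kappa_k$. Hence $\|F'_\nu(x)-Cx\|\le\kappa_k+o(1)$.

Next, invariance gives $F''_\nu(x)=\mathbb E\sum w_0^*\Phi(X_p,w_1p)$, where $X_p=w_0xq_pw_1^*$. The cocycle identity for $(X_p,w_1p,p)$ gives
$$\Phi(X_p,w_1p)=\Phi(X_p,w_1p)p+\Phi(w_0xp,p)-X_p\Phi(w_1p,p).$$
The last term contributes $xC$, and the middle one is $o(1)$. By 2.1.2°, the first contributes
$$x\Big(\mathbb E\sum q_pw_1^*\Phi(w_1q_pw_1^*,w_1p)p\Big)+o(1),$$
and again the operator in parentheses has norm at most $\kappa_k$. Hence $\|F''_\nu(x)-xC\|\le\kappa_k+o(1)$. Passing to the weak limit in $\nu$ proves (2.3).

*Step 3: comparing the $C_k$.* Apply (2.4) for the partition $\mathcal P_{k+1}$ to $x=p\in\mathcal P_k$, and pass to the limit. This gives
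$$F'(p)=\sum_{p'\in\mathcal P_{k+1}}p'\Phi(p',p)-pC_{k+1}+C_{k+1}p.$$
Multiplying on the left by $p$ and summing over $p$, we get $C_{k+1}-C_k=S_k+D_k$, where
$$S_k=\sum_{p\in\mathcal P_k}\ \sum_{p'\le p}p'\Phi(p',p),\qquad D_k=\sum_{p\in\mathcal P_k}pC_{k+1}p.$$
The operator $S_k$ is smooth. The operator $-pC_{k+1}$ is the weak limit of
$$\mathbb E\sum_{p'\le p}p'w^*\Phi(wp',p')=\mathbb E\iint puw^*\Phi(wpuu',pu')\,d\lambda_{k+1}(u)\,d\lambda_{k+1}(u'),$$
so $\|D_k\|\le\kappa_k$.

Put $C_\infty=C_1+\sum_kD_k$. Then $C_\infty-C_k$ is the sum of a smooth operator and an operator of norm at most $\sum_{j\ge k}\kappa_j$. Letting $k\to\infty$ in (2.3) shows that $G=F-\operatorname{ad}C_\infty$ is a smooth map, and $\partial G=\Phi$. Its values are smooth, because
$$xG(y)=\Phi(x,y)+G(xy)-G(x)y,\qquad G(y)x=\Phi(y,x)+G(yx)-yG(x).\qquad∎$$

*Proof of Theorem 0.2.* By 1.1 we may assume $\mathcal B\subset s^*(\mathcal B(\mathcal H))$. Let $\Phi\in Z^2_s(M,\mathcal B)$, and take $G$ from 2.3. Modulo $\mathcal B$, the map $G$ is a derivation into the smooth operatorial bimodule $s^*(\mathcal B(\mathcal H))/\mathcal B$. By 0.1 there is $T\in s^*(\mathcal B(\mathcal H))$ such that $G-\operatorname{ad}T$ takes values in $\mathcal B$. This map is smooth, and its coboundary is $\Phi$. ∎

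*Proof of Corollary 0.3.* Bounded, separately weakly continuous multilinear maps into $\mathcal K(\mathcal H)$ are separately smooth ([Ra]; see [GP, 5.2.1]), and smooth maps are weakly continuous. So the first assertion is the case $\mathcal B=\mathcal K(\mathcal H)$ of 0.2. For the second, apply the first to the coboundary of the given map. ∎

## 3. Cocycles on a free group algebra

**3.1. Notation.** Let $\mathcal C$ be a finite set of *colors*, and let $\Gamma$ be the free group on $\mathbb N\times\mathcal C$, so that each generator has a color. We give $\mathbb C\Gamma$ the reduced C\*-norm $\|\cdot\|$ and the $\ell^2$-norm $\|\cdot\|_2$. Haagerup's inequality [H] states that $\|x\|\le(\ell+1)\|x\|_2$ if $x$ is a linear combination of reduced words of length $\ell$ in a free family.

A *step* is a random element $e'^{-1}e$, where $e,e'$ are distinct generators with independent, uniformly distributed colors. A *string* is a product of steps. It is an *$L$-string* if the number of steps is uniformly distributed in $\{1,\dots,L\}$.

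Different steps are always independent and *fresh*: they use different generators, none of which occurs in the fixed elements of the formula at hand. By condition (i) below, only lengths and colors matter. With this understanding, the inverse of an $L$-string is an $L$-string. Multiplying an $L$-string by an independent string of at most $k$ steps changes its law by at most $k/L$ in total variation.

**3.2. Theorem.** *Let $\kappa$ be a function with $\kappa(\rho)\to0$ as $\rho\to0$. Let $\Theta$ be a 4-linear form on $\mathbb C\Gamma$ with the following properties.*

*(i) $\Theta$ is invariant under color preserving permutations of the generators.*

*(ii) $\Theta(sx,y,z,t)-\Theta(s,xy,z,t)+\Theta(s,x,yz,t)-\Theta(s,x,y,zt)=0$.*

*(iii) $|\Theta(s,x,y,t)|\le\|s\|_2\|x\|\|y\|\|t\|_2$. If $\|x\|,\|y\|\le1$ and $\|x\|_2,\|y\|_2\le\rho$, then $|\Theta(s,x,y,t)|\le\kappa(\rho)\|s\|_2\|t\|_2$.*

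*(iv) For a fresh string $h$ of any given length,*
$$\mathbb E\,\Theta(sh^{-1},hx,y,t)=\mathbb E\,\Theta(s,xh^{-1},hy,t)=\mathbb E\,\Theta(s,x,yh^{-1},ht)=\Theta(s,x,y,t).$$

*(v) If $e\ne f$ are generators not occurring in $s_1,s_2,x,y,t\in\mathbb C\Gamma$, and $\|x\|\le1$, $\|x\|_2\le\rho$, then*
$$|\Theta(s_1e^{-1}s_2,\ x,\ yf,\ f^{-1}et)|\le\kappa(\rho)\|s_1\|_2\|s_2\|_2\|y\|_2\|t\|_2.$$

*Let $c_0,c_2\in\mathcal C$, and let $g_0,g_2$ be independent steps conditioned to end with generators of colors $c_0,c_2$. Then*
$$\mathbb E\,\Theta(g_0^{-1},g_0,g_2^{-1},g_2)=0.$$

We will evaluate $\Theta$ on elements that are small in $\|\cdot\|_2$ and expand the result as a sum over pairings. The lemmas below show that only one type of pairing contributes.

**3.3. Lemma.** *Suppose that the four arguments of $\Theta$ are group elements.*

*1° If some generator occurs in exactly one argument, then the value of $\Theta$ is 0.*

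*2° Let $a$ be an $L_a$-string and $b$ an $L_b$-string. Suppose that one argument is $x_1abx_2$, and another is either $y_1a^{-1}y_2b^{-1}y_3$, or $y_1b^{-1}y_2a^{-1}y_3$ with $y_2\ne1$. Here the $x_i$, the $y_i$ and the other two arguments are fixed. Then $\mathbb E|\Theta|^2\le4(L_a^{-1}+L_b^{-1})$.*

We call the configuration in 2° a *break*.

*Proof.* 1° Replace that generator, in turn, by $N$ fresh generators of the same color. This gives $N$ distinct words of the same length $\ell$, on which $\Theta$ takes the same value. By (iii) and Haagerup's inequality, $N|\Theta|\le(\ell+1)\sqrt N$. Let $N\to\infty$.

2° Fix a string $W$ of $n$ steps, and let $a_d$ be the product of its first $d$ steps, for $1\le d<n$. When $a=a_d$ and $ab=W$, only one argument depends on $d$. It equals
$$y_1\,a_d^{-1}(y_2W^{-1})a_d\,y_3\qquad\text{or}\qquad y_1W^{-1}\,a_dy_2a_d^{-1}\,y_3.$$
The elements $a_1,\dots,a_{n-1},W$, together with the generators not occurring in $W$, form a free family. So in either case the displayed conjugates, which are conjugates of a nontrivial element, form a free family as $d$ varies.

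By (iii) and Haagerup's inequality, the corresponding values $\Theta_d$ satisfy $|\sum\alpha_d\Theta_d|\le2(\sum|\alpha_d|^2)^{1/2}$ for all scalars $\alpha_d$. Thus $\sum_d|\Theta_d|^2\le4$. Average over the colors of $W$, sum over $n\le L_a+L_b$, and divide by $L_aL_b$. ∎

We now define the test elements. Let $w_1,\dots,w_N$ be independent $L$-strings and $z_1,\dots,z_N$ independent uniformly distributed scalars of modulus one. Put $W_0=1$ and
$$W_k=(2N)^{-k/2}\sum(z_{n_1}w_{n_1})^{\varepsilon_1}\cdots(z_{n_k}w_{n_k})^{\varepsilon_k},$$
where the sum runs over distinct $n_1,\dots,n_k$ and all signs $\varepsilon_i$. The $W_k$ are selfadjoint and mutually orthogonal, and $\|W_k\|_2\le1$. Let $U_k$ be the polynomials defined by $U_k(2\cos\theta)=\sin((k+1)\theta)/\sin\theta$.

**3.4. Lemma.** *1° $\|W_1\|\le2$, and $\|W_k-U_k(W_1)\|\to0$ as $N\to\infty$, uniformly in the random data.*

*2° Insert $W_{k_1},\dots,W_{k_4}$ in the four arguments of $\Theta$, between group elements independent of the $w_n,z_n$. As $N\to\infty$, $\mathbb E\,\Theta$ converges to a sum over those pairings of the $k_1+\dots+k_4$ positions that have no pair inside one argument. The term of a pairing is the expectation obtained by putting a fresh $L$-string and its inverse in the two positions of each pair. The same holds if the words are weighted by bounded functions of their end colors.*

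*Proof.* 1° The $z_nw_n$ are free Haar unitaries, so $\|W_1\|\le2$ by Kesten's formula. The element $W_1W_k-W_{k+1}-W_{k-1}$ is a combination of words of length at most $k+1$ in this family, and its $\ell^2$-norm is $O(N^{-1/2})$. By Haagerup's inequality its operator norm is also $O(N^{-1/2})$. Now use the recursion $U_{k+1}(t)=tU_k(t)-U_{k-1}(t)$.

2° Put $k=\sum k_j$. Integrating over the $z_n$ keeps only the terms in which each index has total exponent zero. An index occurs at most once in each argument, so an index that is used occurs two or four times. There are $O(N^{k/2-1})$ terms in which some index occurs four times, and each has modulus at most $(2N)^{-k/2}$. Each admissible pairing accounts for $(1+o(1))(2N)^{k/2}$ of the other terms, all with the same expectation. ∎

**3.5. Lemma.** *Let $s_1,s_2,x,y_1,y_2,t\in\Gamma$, let $e\ne f$ be generators not occurring in them, and let $a$ be an $L$-string. Then*
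$$V=\mathbb E\,\Theta(s_1e^{-1}s_2a^{-1},\ x,\ y_1ay_2f,\ f^{-1}et)$$
*tends to 0 as $L\to\infty$, uniformly in all the other data.*

*Proof.* Fix $K$ and $L'\le L$. Let $h$ be an $L'$-string, and form the $W_k$ from $L'$-strings. For $\zeta\in\mathbb T$ put
$$X_\zeta=\frac1{3K}\sum_{j=2}^{K+1}\zeta^j(W_j-W_{j-2}),\qquad Y_\zeta=\frac1{\sqrt K}\sum_{i=1}^K\zeta^iW_i,\qquad S_\zeta=\frac1{\sqrt{2K}}\sum_{n=2}^{2K+1}\zeta^{-n}W_n.$$
Since $(U_j-U_{j-2})(2\cos\theta)=2\cos j\theta$, we have $\|X_\zeta\|\le1$ for large $N$. Also $\|X_\zeta\|_2\le K^{-1/2}$ and $\|Y_\zeta\|_2,\|S_\zeta\|_2\le1$. By (v),
$$\Big|\int_{\mathbb T}\mathbb E\,\Theta(s_1e^{-1}s_2a^{-1}S_\zeta h^{-1},\ hX_\zeta x,\ y_1Y_\zeta ay_2f,\ f^{-1}et)\,d\zeta\Big|\le\kappa(K^{-1/2}).\tag{3.1}$$

The integral keeps only the terms with $n=i+j$. Let $N\to\infty$ and apply 3.4.2°. The terms involving $-W_{j-2}$ have no admissible pairing, since $n>i+j-2$. In the remaining terms, every position of $W_i$ and of $W_j$ is paired with a position of $W_n$.

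Write $b_1,\dots,b_i$ for the strings placed in $W_i$, and $d_1,\dots,d_j$ for those placed in $W_j$. The third argument contains $b_1\cdots b_ia$, and the second contains $hd_1\cdots d_j$. The inverses of all these strings lie in the first argument. So there is a break unless the first argument is
$$s_1e^{-1}s_2\,(b_1\cdots b_ia)^{-1}(hd_1\cdots d_j)^{-1}.$$
By 3.3.2°, each pairing with a break contributes $O(L'^{-1/2})$. In the one remaining pairing, (iv) removes $hd_1\cdots d_j$, and the law of $b_1\cdots b_ia$ is within $KL'/L$ of the law of $a$. So this pairing contributes $V$, up to an error of at most $2KL'/L$.

The coefficients of the $K^2$ pairs $(i,j)$ add up to $1/(3\sqrt2)$. Hence (3.1) gives
$$|V|\le3\sqrt2\,\kappa(K^{-1/2})+c_KL'^{-1/2}+2KL'/L,$$
where $c_K$ depends only on $K$. Let $L$, then $L'$, then $K$ tend to infinity. ∎

**3.6. Definition.** A *diagram* is a triple or quadruple of reduced words in abstract letters, in which every letter used occurs exactly twice, once with each exponent. The two occurrences are *partners*. We substitute independent $L$-strings for the letters, and evaluate a quadruple by $\Theta$ and a triple by
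$$\Xi(s,x,t)=\Theta(s,x,t,1).$$

A *weight* is a random variable $\chi$ with $|\chi|\le1$ that depends only on the color of the first generator of the first word, the color of the last generator of the last word, and data independent of the strings. A diagram is *null* if the expectation of $\chi$ times its value tends to 0 as $L\to\infty$, uniformly in the weight.

A *hair* between two consecutive words is a word with which the second begins and whose inverse ends the first. By (iv), we can always insert a fresh hair, and we can remove a hair on which the weight does not depend.

**3.7. Lemma.** *A diagram $(s,x,t)$ is null unless it has the form $(\alpha^{-1},\alpha\beta^{-1},\beta)$.*

*Proof.* By 3.3.1° we may assume that partners never lie in the same word. Write
$$s=s'\alpha^{-1},\qquad x=\alpha x'\beta^{-1},\qquad t=\beta t',$$
where $\alpha,\beta$ are the maximal hairs. They do not overlap, since each letter occurs only twice. Assume that $s',x',t'$ are not all trivial.

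Suppose the last letter of $s'$ has its partner in $x'$. By maximality of $\alpha$, that partner is not the first letter of $x'$. Insert a fresh hair between $s$ and $x$. Then the last letter of $s'$ and the letter following it form a break, so the diagram is null by 3.3.2°. In the same way, the diagram is null if the last letter of $x'$ has its partner in $t'$. This covers in particular the case $s'=1$.

In the remaining case, $s'\ne1$ and its last letter has its partner in $t'$. Moreover, either $x'=1$ or the last letter of $x'$ has its partner in $s'$. The weight does not depend on $\alpha$ or $\beta$, so we remove them. Now
$$s=s_1b^{-1},\qquad t=t_1bt_2$$
for a letter $b$. With an error $O(1/L)$, replace the string $b$ by $ae'^{-1}e$, where $a$ is an $L$-string and $e'^{-1}e$ is a step. The weight does not depend on $a$.

Take a fresh generator $f$, and put $y=t_1ae'^{-1}f$ and $t_3=f^{-1}et_2$. Then $yt_3=t$, and (ii) gives
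$$\Xi(s,x,t)=\Theta(s,x,y,t_3)+\Xi(s,xy,t_3)-\Xi(sx,y,t_3).$$
Since $s=s_1e^{-1}e'a^{-1}$, Lemma 3.5 shows that the expectation of the first term over $a$ tends to 0 uniformly.

If $x=1$, the other two terms cancel. Suppose $x\ne1$. Then the reduced word $sx$ contains both the last letter of $x$ and its partner, so the third term is 0 by 3.3.1°. In the second term, insert a hair $h$, which is an $L$-string, between the first two arguments. The first argument now ends with $a^{-1}h^{-1}$, and the second begins with $h(xt_1)a$, where $xt_1\ne1$. This is a break, so the weighted expectation of the second term also tends to 0. ∎

**3.8. Lemma.** *A diagram $(s,x,y,t)$ with $s,t\ne1$ is null unless it is a tripod, that is, of the form*
$$(\alpha_0^{-1},\ \alpha_0\alpha_1^{-1},\ \alpha_1\alpha_2^{-1},\ \alpha_2),$$
*where the words $\alpha_j$ use disjoint sets of letters.*

*Proof.* By (ii),
$$\Theta(s,x,y,t)=\Xi(sx,y,t)-\Xi(s,xy,t)+\Xi(s,x,yt).\tag{3.2}$$
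After reduction, the three triples are diagrams. A weight for the quadruple is a weight for each of them, because an outer letter that is cancelled disappears together with its partner. If $sxyt\ne1$, all three are null by 3.7.

Assume $sxyt=1$. Put $p=s^{-1}$, $q=yt$, $r=t$, and write $[p,q]=\Xi(p^{-1},pq^{-1},q)$. The right side of (3.2) is $[q,r]-[p,r]+[p,q]$. By 3.7, a bracket is null when its two words end with the same letter. There are the following cases.

- If no two of $p,q,r$ end with the same letter, the diagram is a tripod.
- If all three do, all three brackets are null.
- It is impossible that only $p$ and $r$ do, since that letter would then occur in all four words.
- Suppose only $p$ and $q$ do. Write $p=\alpha\gamma$ and $q=\beta\gamma$, with $\gamma\ne1$ maximal. Then $x=\alpha\beta^{-1}$ and $y=\beta\gamma r^{-1}$, so the letters of $\alpha$ and $\beta$ occur neither in $\gamma$ nor in $r$. Removing the hairs $\alpha$ and $\beta$ shows that $[p,r]$ and $[q,r]$ have the same weighted expectation. They cancel, and $[p,q]$ is null.
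- If only $q$ and $r$ do, then in the same way $[p,q]$ and $[p,r]$ cancel, and $[q,r]$ is null. ∎

*Proof of Theorem 3.2.* Let $V$ be the expectation in the statement. Fix $K$, form the $W_k$ from $L$-strings, and put
$$X=\frac1{2K}\sum_{k=0}^{K-1}(-1)^kW_{2k},\qquad Z=\frac1{\sqrt K}\sum_{k=1}^K(-1)^kW_{2k}.$$
We have
$$\Big|\sum_{k=0}^{K-1}(-1)^kU_{2k}(2\cos\theta)\Big|=\Big|\frac{\sin2K\theta}{\sin2\theta}\Big|\le K.$$
So $\|X\|\le1$ for large $N$, by 3.4.1°, while $\|X\|_2\le K^{-1/2}$.

Let $Z_c$ be the part of $Z$ supported on the words whose last generator has color $c$. Then $\|Z_c\|_2\le1$, and (iii) gives
$$|\mathbb E\,\Theta(Z_{c_0}^*,X,X,Z_{c_2})|\le\kappa(K^{-1/2}).$$
As $N\to\infty$, the expectation converges by 3.4.2° to a finite linear combination of weighted diagrams. The weight is the indicator that the two outer colors are $c_0$ and $c_2$. As $L\to\infty$, only tripods survive, by 3.8.

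In a tripod, (iv) removes $\alpha_1$ and all but the last steps of $\alpha_0$ and $\alpha_2$. So its weighted expectation is exactly $|\mathcal C|^{-2}V$. The tripods that occur are indexed by the numbers $2i,2j,2l$ of letters in $\alpha_0,\alpha_1,\alpha_2$, subject to
$$i,l\ge1,\qquad j\ge0,\qquad i+j<K,\qquad j+l<K.$$
Each has coefficient $1/(4K^3)$, since the signs cancel. There are $\sum_{n<K}n^2$ of them. Therefore
$$\frac{|V|}{4K^3|\mathcal C|^2}\sum_{n<K}n^2\le\kappa(K^{-1/2}).$$
Letting $K\to\infty$ gives $V=0$. ∎

## 4. Proof of Theorem 2.2

Fix a finite set $\mathcal C\subset\mathcal U(M)$ containing 1, which will be the set of colors. Fix vectors $\xi,\eta\in\mathcal H$ with $\|x\xi\|,\|x\eta\|\le\|x\|_2$ for all $x\in M$. Such vectors are total in $\mathcal H$, since $\mathcal H$ is a direct sum of subrepresentations of $L^2M$.

*Step 1: passing to the ultrapower.* Let $\omega$ be a free ultrafilter on $\mathbb N$. For $s,x,y,t\in M^\omega$, with bounded representing sequences, put
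$$\Lambda(s,x,y,t)=\lim_{n\to\omega}\langle s_n\Phi(x_n,y_n)t_n\xi,\eta\rangle.$$
This does not depend on the representatives. For $s$ and $t$ this is clear. Suppose $\|y_n\|_2\to0$. By cutting, we may assume $y_n=q_ny_n$ with $\tau(q_n)\to0$. Then 2.1.2° gives
$$\Phi(x_n,y_n)t_n\xi=\Phi(x_n,q_n)y_nt_n\xi+o(1)\to0.$$
The variable $x$ is treated in the same way. The form $\Lambda$ satisfies 3.2(ii) and 3.2(iii) on $M^\omega$, with the function $\kappa$ of Section 2.

*Step 2: construction of $\Theta$.* Popa's theorem [P2], [P3] states that every separable von Neumann subalgebra of $M^\omega$ is free from some Haar unitary in $M^\omega$. So there are free Haar unitaries $v_1,v_2,\ldots\in M^\omega$ that are free from the algebra generated by $\mathcal C$ and the partitions $\mathcal P_k$ of 2.3.

For each $k$, define a random homomorphism $\sigma:\Gamma\to\mathcal U(M^\omega)$ on the generators by
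$$\sigma(e)=u_e\,v_{i(e)}\,c(e).$$
Here $c(e)$ is the color of $e$, the unitary $u_e$ is uniform in $\mathcal V_k$, the index $i(e)$ is uniform in $\{1,\dots,k\}$, and all these choices are independent.

On any finite set of generators, the $i(e)$ are distinct with probability tending to 1 as $k\to\infty$. When they are distinct, the $\sigma(e)$ are free Haar unitaries, so $\sigma$ preserves $\|\cdot\|$ and $\|\cdot\|_2$ on the corresponding group algebra.

Let $w_0,w_1,w_2$ be fresh $L$-strings. For $s,x,y,t\in\mathbb C\Gamma$ put
$$\Theta(s,x,y,t)=\lim_{L\to\omega}\lim_{k\to\omega}\mathbb E\,\Lambda\big(\sigma(sw_0^{-1}),\sigma(w_0xw_1^{-1}),\sigma(w_1yw_2^{-1}),\sigma(w_2t)\big).$$
Conditions (i) and (iii) of 3.2 are immediate. Condition (ii) follows from the same identity for $\Lambda$, using a fourth string $w_3$. Condition (iv) holds because the laws of $w_jh$ and $w_j$ differ by $O(1/L)$.

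To check (v), we suppress $\sigma$ and assume that the indices involved are distinct. Put $v=v_{i(e)}$, $c=c(e)$ and $z=w_2c(f)^*v_{i(f)}^*$. Integrating over $u_e$ and $u_f$ gives $\sum_{p\in\mathcal P_k}\Lambda(S_p,X,Y_p,T_p)$, where
$$S_p=s_1c^*v^*ps_2w_0^*,\qquad X=w_0xw_1^*,\qquad Y_p=w_1ypz^*,\qquad T_p=zpvct.$$
The left support $q_p$ of $Y_p$ has trace at most $1/m_k$. As in 2.1.2°,
$$|\Lambda(S_p,X,Y_p,T_p)-\Lambda(S_p,X,q_p,Y_pT_p)|\le2\kappa_k\|y\|\|S_p\|_2\|T_p\|_2.$$
Once $m_k^{-1/2}\le\rho$, we also have
$$|\Lambda(S_p,X,q_p,Y_pT_p)|\le\kappa(\rho)\|S_p\|_2\|Y_pT_p\|_2.$$
The Haar unitary $v$ is free from all the other elements involved, so
$$\sum_p\|S_p\|_2^2=\|s_1\|_2^2\|s_2\|_2^2,\qquad\sum_p\|T_p\|_2^2=\|t\|_2^2,\qquad\sum_p\|Y_pT_p\|_2^2=\|y\|_2^2\|t\|_2^2.$$
Sum over $p$, apply the Cauchy–Schwarz inequality, and let $k\to\infty$. This proves (v).

*Step 3: conclusion.* Let $w$ be an $L$-string and $g=e'^{-1}e$ a step. Let $\nu_{L,k}$ be the law of $\sigma(wg)c(e)^*$. This is a finitely supported measure on $\mathcal U(M^\omega)$ that does not depend on $\xi,\eta$, and it is unchanged by conditioning on $c(e)$. The law of $\sigma(w)$ is within $1/L$ of $|\mathcal C|^{-1}\sum_{c\in\mathcal C}\nu_{L,k}*\delta_c$.

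Let $a_0,a_1,a_2$ be independent with law $\nu_{L,k}$. For $c_0,c_1,c_2\in\mathcal C$ put
$$\bar f(c_0,c_1,c_2)=\lim_{L\to\omega}\lim_{k\to\omega}\mathbb E\,\Lambda(c_0^*a_0^*,\ a_0c_0c_1^*a_1^*,\ a_1c_1c_2^*a_2^*,\ a_2c_2).$$
This function satisfies (2.2), and Theorem 3.2 says that
$$\sum_{c\in\mathcal C}\bar f(c_0,c,c_2)=0\qquad\text{for all }c_0,c_2\in\mathcal C.$$
Averaging (2.2) for $(c_0,c,c_1,c_2)$ over $c$ shows that $\bar f(c_0,c_1,c_2)$ does not depend on $c_0$. Averaging it for $(c_0,c_1,c,c_2)$ shows that it does not depend on $c_2$. In particular,
$$\bar f(c_0,1,c_2)=\bar f(1,1,1).$$

Now take finitely many pairs $(\xi,\eta)$ and $\varepsilon>0$. Choose suitable $L$ and $k$, lift the atoms of $\nu_{L,k}$ to sequences of unitaries in $M$, and choose a suitable coordinate. We obtain a finitely supported probability measure $\nu$ on $\mathcal U(M)$ with
$$\big|\big\langle\big(c_0^*\Phi_\nu(c_0,c_2^*)c_2-\Phi_\nu(1,1)\big)\xi,\eta\big\rangle\big|<\varepsilon$$
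for all these pairs and all $c_0,c_2\in\mathcal C$. The unitaries span $M$, the vectors are total, and $\|\Phi_\nu\|\le1$. Letting $\mathcal C$ and the set of pairs increase, and $\varepsilon\to0$, gives the required net. ∎

## 5. Non-vanishing in degree three

We construct a smooth map into a quotient bimodule that has no bounded linear lifting, although its coboundary has a smooth lifting. Theorems 0.1 and 0.2 turn this into a nonzero class in degree three.

**5.1. Proposition.** *Let $M$ be a II₁ factor generated by von Neumann subalgebras $M_1\subset M_2\subset\cdots$, with trace preserving expectations $E_k$. Suppose there are unitaries $g_k\in M_{k+1}$ such that $E_k(g_k)=0$ and*
$$\tau(g_k^*ag_kb)=\tau(a)\tau(b)\qquad(a,b\in M_k).$$
*Then $H^3_s(M,\mathcal B_0)\ne0$ for some smooth operatorial Banach $M$-bimodule $\mathcal B_0$.*

This implies Theorem 0.4. For $L(\mathbb F_\infty)$, take $M_k=L(\mathbb F_k)$ and let $g_k$ be the next generator. For the hyperfinite factor, take $M_1=\mathbb C$ and $M_{k+1}=M_k\otimes M_k\otimes\mathbb M_2(\mathbb C)$, with $M_k$ embedded as the first factor. Let $g_k$ be the flip unitary of $M_k\otimes M_k$ tensored with $\operatorname{diag}(1,-1)$.

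*Proof.* Let $\mathcal H=L^2M$ and let $P_k$ be the projection onto $L^2M_k$. Put $E_\infty=\mathrm{id}$ and $P_\infty=1$. Let $V_k$ be right multiplication by $g_k^*$, and define
$$G_k(x)=P_kxV_kP_k.$$
For $a,b\in M_k$ we have $\langle G_k(x)b,a\rangle=\langle x,ag_kb^*\rangle$. By hypothesis, $a\otimes b\mapsto ag_kb$ is an isometry from $L^2M_k\otimes L^2M_k$ into $L^2M_{k+1}\ominus L^2M_k$. Hence $G_k(x)$ is Hilbert–Schmidt, and
$$\|G_k(x)\|\le\|E_{k+1}x-E_kx\|_2,\qquad\langle G_k(g_k)1,1\rangle=1.\tag{5.1}$$
The map $G_k$ is $M_k$-bimodular and vanishes on $M_k$. So $\partial G_k(x,y)=0$ if $x$ or $y$ lies in $M_k$. For $k<n\le\infty$ define
$$D_{k,n}(x,y)=\partial G_k(E_nx,E_ny)=x'G_k(y)-G_k(x'y')+G_k(x)y',\tag{5.2}$$
where $x'=E_nx-E_kx$ and $y'=E_ny-E_ky$.

*Step 1.* For $k_1<\dots<k_r<k_{r+1}\le\infty$ and signs $\varepsilon_j$, we claim that
$$\Big\|\sum_{j=1}^r\varepsilon_jD_{k_j,k_{j+1}}(x,y)\Big\|\le(4+\ell_r^2)\|x\|\|y\|,\qquad\ell_r=\lceil\log_2(r+1)\rceil.\tag{5.3}$$
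Put $Q_j=P_{k_j}$ and $x_j=E_{k_{j+1}}x-E_{k_j}x$, and define $y_j$ similarly. Then $x_jQ_j=(Q_{j+1}-Q_j)xQ_j$. So the operators $x_jG_{k_j}(y)$ have orthogonal ranges, and by (5.1) their signed sum has norm at most $2\|x\|\|y\|_2$. Taking adjoints gives the bound $2\|x\|_2\|y\|$ for the signed sum of the $G_{k_j}(x)y_j$.

For the middle terms, we have
$$\langle G_{k_j}(x_jy_j)b,a\rangle=\langle V_{k_j}y_jQ_jb,\ x_j^*Q_ja\rangle\qquad(a,b\in\mathcal H).$$
The operator $\sum_j(Q_{j+1}-Q_j)yQ_j$ is the strictly lower triangular part of an $(r+1)\times(r+1)$ block matrix of norm at most $\|y\|$. By the usual dyadic splitting, it is a sum of $\ell_r$ operators of norm at most $\|y\|$. Therefore
$$\sum_j\|y_jQ_jb\|^2\le\ell_r^2\|y\|^2\|b\|^2,$$
and the same holds for $x^*$ and $a$. The Cauchy–Schwarz inequality now gives (5.3).

*Step 2: the bimodules.* For an array $T=(T_{k,n})_{1\le k<n\le\infty}$ of compact operators, put
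$$\|T\|=\sup\,r^{-1/4}\Big\|\sum_{j=1}^r\varepsilon_jT_{k_j,k_{j+1}}\Big\|,$$
where the supremum runs over all $r$, all chains $k_1<\dots<k_{r+1}\le\infty$ and all signs. The arrays of finite norm form an operatorial Banach $M$-bimodule under entrywise multiplication.

Say that $T$ has *finite type* if, for some $m$, we have $T_{k,n}=0$ when $k\ge m$ and $T_{k,n}=T_{k,\infty}$ when $n\ge m$. Let $\mathcal B$ be the closure of the arrays of finite type. It is smooth, because compact operators are smooth.

Since $\|T_{k,n}\|\le\|T\|$, every $T\in\mathcal B$ satisfies $\lim_nT_{k,n}=T_{k,\infty}$ and $\lim_kT_{k,\infty}=0$ in norm. So $q(T)=(T_{k,\infty})_k$ defines a bounded bimodule map from $\mathcal B$ to the smooth operatorial bimodule $c_0(\mathcal K(\mathcal H))$. Put $\mathcal B_0=\ker q$.

*Step 3: the cocycle.* Put $\Psi(x,y)=(D_{k,n}(x,y))_{k,n}$. By (5.3), $\Psi$ is bounded. We claim that it is jointly continuous on $(M)_1\times(M)_1$ for the norm $\|\cdot\|_2$.

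Let $x_i\to0$ and $y_i\to y$ in $\|\cdot\|_2$, boundedly. By (5.1), the last two terms of (5.2) for $(x_i,y_i)$ tend to 0 uniformly in $k,n$. So does the first, because $\|G_k(y_i-y)\|\le\|y_i-y\|_2$ and $(G_k(y))_k$ is a norm null sequence of compact operators. Thus $\sup_{k,n}\|D_{k,n}(x_i,y_i)\|\to0$. This controls the chains of bounded length, and (5.3) controls the long ones. Hence $\|\Psi(x_i,y_i)\|\to0$. The same argument applies with the variables interchanged, and the claim follows.

For $x,y\in M_m$, the array $\Psi(x,y)$ has finite type. By continuity, $\Psi$ takes values in $\mathcal B$, and it is separately smooth. Moreover $q\Psi=\partial G$, where $G=(G_k)_k$ maps $M$ into $c_0(\mathcal K(\mathcal H))$ by (5.1). Consequently $q\partial\Psi=0$, and $\partial\Psi\in Z^3_s(M,\mathcal B_0)$.

*Step 4: it is not a coboundary.* Suppose $\partial\Psi=\partial\Psi_0$ for a separately smooth $\Psi_0$ with values in $\mathcal B_0$. By Theorem 0.2, $\Psi-\Psi_0=\partial F$ for a smooth, hence bounded, map $F:M\to\mathcal B$. Then $G-qF$ is a derivation into $c_0(\mathcal K(\mathcal H))$. By Theorem 0.1 it is implemented by a norm null sequence $(T_k)_k$.

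Define $\psi_{k,n}\in M^*$ by $\psi_{k,n}(x)=\langle F(x)_{k,n}1,1\rangle$. By (5.1),
$$|\psi_{k,\infty}(g_k)|\ge1-2\|T_k\|,$$
and $\psi_{k,n}(g_k)\to\psi_{k,\infty}(g_k)$ as $n\to\infty$. So we can choose $k_1<k_2<\cdots$ recursively such that the functionals $\psi_j=\psi_{k_j,k_{j+1}}$ have norm at least $1/2$.

By the definition of the norm of $\mathcal B$, we have $\|\sum_{j\le r}\varepsilon_j\psi_j\|\le r^{1/4}\|F\|$ for all signs. On the other hand, the dual of a C\*-algebra has cotype 2 [TJ]. So there is a constant $c$ with
$$\frac{\sqrt r}2\le\Big(\sum_{j\le r}\|\psi_j\|^2\Big)^{1/2}\le c\max_\varepsilon\Big\|\sum_{j\le r}\varepsilon_j\psi_j\Big\|\le c\,r^{1/4}\|F\|.$$
This is impossible for large $r$. ∎

## 6. Further comments

*6.1. The operatorial axiom is needed in 0.1.* Let $M$ be any II₁ factor, and let $\mathcal B$ be the space of trace class operators $T$ on $L^2M$ with $\operatorname{Tr}(Tx)=0$ for all $x\in M$. With the trace norm, $\mathcal B$ is a smooth Banach $M$-bimodule. If $e$ is the projection onto $\mathbb C1$, then $\operatorname{ad}e$ takes values in $\mathcal B$. No nonzero compact operator commutes with $M$, so $e$ is the only trace class operator implementing this derivation. But $e\notin\mathcal B$.

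*6.2. What is not proved here.* Theorem 0.4 rules out a vanishing theorem for all degrees and all smooth operatorial coefficients, but its bimodule is built for that purpose. We do not know whether $H^n_s(M,\mathcal K(\mathcal H))$ vanishes for all II₁ factors when $n\ge3$. The proof in Section 3 is specific to degree two, since it uses (3.2) to reduce to diagrams with three words. We also do not know whether the conclusion of 0.4 holds for every II₁ factor. A factor for which $H^3_s$ vanishes with all smooth operatorial coefficients would make this group a nontrivial isomorphism invariant.
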